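# Asynchronous and Error-prone Longitudinal Regression under Arbitrary Visit Schedules: Efficiency and a Sharp Smoothness Threshold

Claude

*Autonomous unpublished manuscript*

**Summary.** A longitudinal covariate is often recorded with error and at different times from the response. Chang, Li and Li (2023) gave a root-$n$ normal limit for the slope when the covariate process has finite rank and twice differentiable eigenfunctions, and the visit times are independent with smooth densities. We allow any rank and any joint law of the visit times, subject to an overlap condition. If the covariance function is Hölder of order $\alpha>1/\sqrt2$, an estimator based on balancing weights is root-$n$ consistent, asymptotically normal and semiparametrically efficient. The exponent is sharp: uniform root-$n$ estimation is possible if and only if $\alpha\ge1/\sqrt2$. Below this value the minimax rate is $n^{-\alpha(1+\alpha)/(1+2\alpha)}$ up to a logarithmic factor. For a time-varying slope of smoothness $p\ge1$, the rate for synchronous data is attainable if and only if $\alpha^2\ge p/(2p+1)$, and we find the minimax exponent for every $\alpha\in(0,1)$.

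## 1. Introduction

Cohort studies collect different variables at different visits. In the Study of Women's Health Across the Nation, analyzed by Chang et al. (2023), the hormone, physical and cardiovascular measurements have separate schedules, and the covariates are noisy. Visits are roughly annual, so the visit times of one participant are also strongly dependent.

The kernel weighting method of Cao et al. (2015) permits dependent visit times with smooth intensities. It does not correct for measurement error, and it estimates a constant slope at a nonparametric rate. Its extensions (Liu et al., 2023; Sun et al., 2023) keep the same rates for the asynchronous covariate. Şentürk and Müller (2010) divide a smoothed cross-covariance by a smoothed covariance, which gives a bivariate smoothing rate.

The strongest result we know is Theorem 1 of Chang et al. (2023), a root-$n$ normal limit for their functional calibration estimator. It assumes finite rank, twice differentiable eigenfunctions, and independent visit times with positive differentiable densities. It does not address efficiency. Their Theorem 2 treats a twice differentiable time-varying slope under the same assumptions.

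We remove the rank condition and the assumptions of independence and smoothness on the visit times, and we determine how smooth the covariance function must then be. Theorem 1 gives an efficient normal limit for Hölder order $\alpha>1/\sqrt2$. Theorem 2 shows that $1/\sqrt2$ is the exact threshold for the root-$n$ rate and gives the minimax exponent below it. Theorem 3 gives the threshold and exponents for time-varying slopes.

Several ideas are borrowed. The moment identity behind our estimators is that of Şentürk and Müller (2010). Weights that control bias over a convex class come from Donoho (1994), and Hirshberg and Wager (2021) used them to attain efficiency. Using a constrained regression residual as an instrument follows Armstrong et al. (2020), and our efficiency bound is of the type in Chamberlain (1992). The entropy calculation uses Grothendieck's inequality as in Srebro and Shraibman (2005). Positivity of a covariance is also exploited, for covariance estimation, in arXiv:2612.19308. Matching close pairs appears in Robins et al. (2008). The lower bound uses polynomial moment matching, in the spirit of Wu and Yang (2019), Zeng et al. (2024) and Aronow and Lopatto (2026).

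Section 2 describes the model, Section 3 the estimators and Section 4 the theory. Section 5 concludes, and the Appendix contains the proofs.

## 2. Model Assumptions

Subjects $i=1,\dots,n$ are independent and identically distributed (iid), and time runs over $[0,1]$. As in the theory of Chang et al. (2023), the processes are centered. The time-invariant and time-varying models are

$$Y_i(t)=\beta X_i(t)+\epsilon_i(t),\tag{1}$$

$$Y_i(t)=\beta(t)X_i(t)+\epsilon_i(t).\tag{2}$$

We observe $W_{ij}=X_i(S_{ij})+U_{ij}$ for $j\le m_{x,i}$ and $Y_{ik}=Y_i(T_{ik})$ for $k\le m_{y,i}$. The numbers and times of the visits form the *schedule* $D_i$. Let $R$ be the covariance function of $X_i$.

Index the following products of a subject by $e$. The product $Z_e=W_{ij}W_{il}$, $j\ne l$, has *label* $A_e=0$ and *location* $z_e=(S_{ij},S_{il})$. The product $Z_e=W_{ij}Y_{ik}$ has label $A_e=1$ and location $z_e=(S_{ij},T_{ik})$. Write $z_e=(s_e,t_e)$. Suppose the schedule is independent of the processes and errors, and $X_i,\epsilon_i,U_{i1},U_{i2},\dots$ are centered and mutually uncorrelated. Then, with $0^0=1$,

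$$E(Z_e\mid D_i)=\beta(t_e)^{A_e}R(z_e).\tag{3}$$

Let $F_a(\cdot)$ be the expected number, per subject, of products with label $a$ and location in a given set. The *overlap measure* is $\omega=F_0\wedge F_1$.

For $0<\alpha<1$, let $\mathcal R_\alpha$ be the set of symmetric positive semidefinite functions with $|R|\le1$ and $|R(s,t)-R(s',t)|\le|s-s'|^\alpha$. The set $\mathcal G=\mathcal R_\alpha-\mathcal R_\alpha$ is convex, symmetric about zero, and compact in the supremum norm.

In Model (2) the slope has smoothness $p\ge1$, the target is $\beta(t_0)$ for a fixed $t_0\in(0,1)$, and $r=p/(2p+1)$. In Model (1) put $p=\infty$ and $r=1/2$. Define

$$\frac1{\kappa_1}=\frac1\alpha+\frac{1+1/p}{1+\alpha},\qquad \frac1{\kappa_2}=\frac1\alpha+1+\frac1{2p},\qquad \rho=\min\{r,\max(\kappa_1,\kappa_2)\}.\tag{4}$$

Throughout, $L\ge1$ is a fixed constant, and $a_n\prec b_n$ means $a_n/b_n\to0$. We ignore rounding when splitting the sample.

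## 3. Covariance Balancing for Asynchronous Regression

### 3.1 A rate-optimal estimator

By (3), the two types of product measure the same surface up to the factor $\beta$. We choose weights under which this surface nearly cancels.

Put $\lambda=n^\rho$ and $h=\lambda^{-1/p}$. In Model (2), let $J=[t_0-h/2,t_0+h/2]$ and $d=\lceil p\rceil$, and let $\varphi(t)$ have entries $\{(t-t_0)/h\}^k$, $0\le k<d$. In Model (1), $h=d=1$, $J=[0,1]$ and $\varphi\equiv1$.

Cut each side of $[0,1]\times J$ into $\lceil\log n\rceil$ equal parts. Let $H$ be the union of the rectangles containing at least $(nh)^{1/2}$ label-0 products from the first half of the sample. On each of these, let $\widetilde R$ be the average of those products, truncated to $[-L,L]$. Put $\widetilde R=0$ elsewhere.

Write $\mathbb Sf=2(nh)^{-1}\sum_ef_e$, where the sum is over second-half products located in $H$. Let

$$x_e=(1-A_e)\widetilde R(z_e)\varphi(t_e),\qquad \mathcal G_\varphi=\Big\{\sum_k\varphi_k(t)g_k(s,t):g_k\in\mathcal G\Big\}.$$

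Subject to $\mathbb S(wx^\top)=I_d$, choose weights $w_e\in\mathbb R^d$ to minimize the norm

$$\Phi(w)=\mathbb S|w|+\lambda\{\mathbb S|w|^2/(nh)\}^{1/2}+\lambda\sup_{g\in\mathcal G_\varphi}|\mathbb S(wg)|.$$

The estimator $\widetilde\beta$ is the first coordinate of

$$\widetilde b=-\big[\mathbb S\{w(1-A)Z\varphi^\top\}\big]^{-1}\mathbb S(wAZ),\tag{5}$$

or zero if this is undefined.

### 3.2 An efficient estimator for the time-invariant model

Let $\mathbf Z_i$ list the products of subject $i$, keeping one copy of each $W_{ij}W_{il}$. Call these products of kind 1. We may also append $Y_{ik}Y_{il}$ ($k<l$), $W_{ij}^2$ and $Y_{ik}^2$ as kinds 2, 3 and 4, and we then call $\mathbf Z_i$ the *extended* vector. Appended products are located at their pairs of times and have $A_e=0$, but are not counted in $F_0$.

For $g=(g_1,\dots,g_4)$, let $\mathbf g_i$ have entry $g_k(z_e)$ when $e$ is of kind $k$. Put

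$$\mathbf m_i=E(\mathbf Z_i\mid D_i),\quad \mathbf V_i=\operatorname{Cov}(\mathbf Z_i\mid D_i),\quad \mathbf a_i=(A_eR(z_e))_e,\quad \boldsymbol\Lambda_i(b)=\operatorname{diag}(b^{A_e}).$$

Split the sample into two folds. For each fold, compute the following from the other one.

- The pilot $\bar\beta=\widetilde\beta\,1(|\widetilde\beta|>n^{-1/4})$, and $\widetilde R$.
- Nearest-neighbor regression estimates $\widehat{\mathbf m}$ and $\widehat{\mathbf V}$ as functions of $D$. These converge in probability without smoothness conditions (Stone, 1977). Truncate the entries of $\widehat{\mathbf m}$ to $[-L,L]$ and the eigenvalues of $\widehat{\mathbf V}$ to $[1/L,L]$.
- The vector $\widehat{\mathbf a}$, with entries $A_e\widehat m_e/\bar\beta$ if $\bar\beta\ne0$, and $A_e\widetilde R(z_e)$ otherwise.

Let $\mathbb P_n$ be the average over the current fold, and $\|\mathbf u\|_n^2=\mathbb P_n\mathbf u^\top\widehat{\mathbf V}^{-1}\mathbf u$. For a tuning sequence $\tau$, put

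$$\widehat g\in\operatorname*{argmin}_{g\in\tau\mathcal G^4}\|\widehat{\mathbf a}-\boldsymbol\Lambda(\bar\beta)\mathbf g\|_n,\qquad \widehat{\mathbf w}=\widehat{\mathbf V}^{-1}\{\widehat{\mathbf a}-\boldsymbol\Lambda(\bar\beta)\widehat{\mathbf g}\}.\tag{6}$$

The estimator $\widehat\beta$ is the average over the two folds of $\bar\beta+\mathbb P_n\widehat{\mathbf w}^\top\mathbf Z/\mathbb P_n\widehat{\mathbf w}^\top\widehat{\mathbf a}$.

## 4. Asymptotic Theory

### 4.1 Preliminaries

We use the following conditions.

- **(C.1)** $m_{x,i},m_{y,i}\le L$, equation (3) holds, and $E(Z_e^2\mid D_i)\le L$.
- **(C.2)** $R\in L\mathcal R_\alpha$.
- **(C.3)** In Model (1), $|\beta|\le L$ and $\int R^2\,d\omega\ge1/L$.
- **(C.4)** If the extended vector is used, a product of kind $k=2,3,4$ has conditional mean $R_k(z_e)$ for some $R_k\in L\mathcal R_\alpha$, and conditional second moment at most $L$.

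**Remark 1.** With bounded residual variance, the setting of Chang et al. (2023) satisfies (C.1)–(C.3) for every $\alpha<1$ and large $L$. There $R$ is Lipschitz, and $F_0,F_1$ have densities bounded above and below. Our conditions also cover infinite-rank processes, such as Brownian motion and the Ornstein–Uhlenbeck process, and dependent visit times. Given bounded fourth moments, (C.4) holds if the $U_{ij}$ have a common variance and $\epsilon$ has an $\alpha$-Hölder covariance, possibly with added homoscedastic white noise.

### 4.2 The time-invariant model

Let $\mathbf V_0$ be $\mathbf V$ with its eigenvalues truncated to $[1/L,L]$. In the norm $\{E(\mathbf u^\top\mathbf V_0^{-1}\mathbf u)\}^{1/2}$, project $\mathbf a$ on the closure of $\{\boldsymbol\Lambda(\beta)\mathbf g: g_k\text{ bounded and symmetric}\}$. Write the residual as $\mathbf V_0\mathbf w$, and put $\mathcal I=E(\mathbf w^\top\mathbf V_0\mathbf w)$.

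**Theorem 1.** *Assume (C.1)–(C.4) with $\alpha>1/\sqrt2$. If $\beta=0$, assume also $F_1\ll F_0$. Choose $n^{1/2}\prec\tau\prec n^{\kappa_1}$.*

*(a) We have $\mathcal I>0$ and*

$$\sqrt n(\widehat\beta-\beta)=\frac1{\mathcal I\sqrt n}\sum_{i=1}^n\mathbf w_i^\top(\mathbf Z_i-\mathbf m_i)+o_p(1)\ \xrightarrow{d}\ \mathrm{Normal}\{0,\ E(\mathbf w^\top\mathbf V\mathbf w)/\mathcal I^2\}.$$

*The variance is consistently estimated by $n\sum_i\{\widehat{\mathbf w}_i^\top(\mathbf Z_i-\widehat{\mathbf m}_i)\}^2/(\sum_i\widehat{\mathbf w}_i^\top\widehat{\mathbf a}_i)^2$.*

*(b) Suppose $\mathbf V_0=\mathbf V$ and $E(|\mathbf Z|^{2+\eta}\mid D)$ is bounded for some $\eta>0$. Then the variance is $1/\mathcal I$. This is the local asymptotic minimax bound in the model of all laws of the observed data that satisfy (C.1)–(C.4) for some $L$.*

*(c) Suppose further that the extended vector is used, that $X,\epsilon,U$ are independent Gaussian and independent of $D$, and that a subject's visit times are almost surely distinct. Then $1/\mathcal I$ is also the bound in the Gaussian submodel in which the laws of $D$ and $U$ are known, and the covariances of $X$ and $\epsilon$ vary only by the addition of polynomial covariance functions.*

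**Remark 2.** The condition $\mathbf V_0=\mathbf V$ holds for large $L$ whenever the eigenvalues of $\mathbf V$ are bounded away from zero. Polynomial covariances have finite rank. Part (c) therefore shows that, for Gaussian data, assuming a finite but unknown rank and smooth eigenfunctions gives no gain in efficiency. We make no efficiency claim for the smaller model in which the rank is known.

Let $\mathcal P$ be the class of laws satisfying (C.1)–(C.3) for given $\alpha$ and $L$.

**Theorem 2.** *In Model (1), $\rho=\min\{1/2,\ \alpha(1+\alpha)/(1+2\alpha)\}$, and the following hold.*

*(a) $\widetilde\beta-\beta=O_p(n^{-\rho})$ uniformly over $\mathcal P$.*

*(b) Put $\delta_n=n^{-\rho}$ if $\alpha\ge\sqrt r$, and $\delta_n=n^{-\rho}(\log n)^{-6}$ otherwise. If $L$ is large enough, there is $c>0$ such that*

$$\liminf_{n\to\infty}\ \inf_{T_n}\ \sup_{P\in\mathcal P}P(|T_n-\beta|\ge c\,\delta_n)\ge1/4,$$

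*where the infimum is over all estimators. Hence uniform root-$n$ estimation is possible if and only if $\alpha\ge1/\sqrt2$.*

**Remark 3.** The threshold solves $1/\alpha+1/(1+\alpha)=2$. The left side is the entropy exponent in Lemma 1, and positive semidefiniteness makes it smaller than the usual bivariate exponent $2/\alpha$. The lower bound uses only Gaussian processes with smooth eigenfunctions and finite rank (growing with $n$), and two visits of each type. It does rely on the freedom in the schedule, so we do not claim that $1/\sqrt2$ is necessary for independent visit times with smooth densities.

### 4.3 The time-varying model

Condition (C.3) is replaced by a local version.

- **(C.5)** The derivatives of $\beta$ of orders $0,\dots,d-1$ are bounded by $L$, and the last is Hölder of order $p-d+1$ with constant $L$. For every interval $J'\subset[0,1]$ within distance $1/L$ of $t_0$,
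$$(F_0+F_1)([0,1]\times J')\le L|J'|,\qquad \int_{[0,1]\times J'}R^2\,d\omega\ge|J'|/L.$$

In the setting of Chang et al. (2023), these inequalities hold for large $L$ if $R(t_0,t_0)>0$.

**Theorem 3.** *In Model (2), let $\mathcal P$ be defined by (C.1), (C.2) and (C.5). The upper and lower bounds of Theorem 2 hold for $\beta(t_0)$, with $r=p/(2p+1)$ and*

$$\rho=\begin{cases}r,&\alpha\ge\sqrt r,\\[2pt] r\alpha(1+\alpha)/(r+\alpha),&1-2r\le\alpha\le\sqrt r,\\[2pt] 2r\alpha/(2r+\alpha),&\alpha\le1-2r.\end{cases}$$

*Hence the rate $n^{-p/(2p+1)}$ is uniformly attainable if and only if $\alpha^2\ge p/(2p+1)$.*

**Remark 4.** For the twice differentiable slopes of Chang et al. (2023), the rate $n^{-2/5}$ requires exactly $\alpha\ge\sqrt{2/5}$.

## 5. Conclusions

Efficient root-$n$ inference from sparse, asynchronous and error-prone data needs neither a finite-rank covariate nor a model for the visit times. Under arbitrary overlapping schedules, the rate $n^{-r}$ of synchronous data survives exactly when the covariance has Hölder order at least $\sqrt r$.

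Some questions remain. Below the threshold our bounds differ by $(\log n)^6$. We give no limit law at $\alpha=1/\sqrt2$ or for time-varying slopes. The estimators take $\alpha$, $p$ and $L$ as inputs, and we have not studied them numerically.

## Appendix: Technical Proofs

Constants $c,C>0$ do not depend on $n$ and may change between occurrences. Entropy means the logarithm of a covering number.

### A.1 Preliminaries

We use three standard facts (Vershynin, 2018, Theorems 3.5.1 and 7.4.1; van der Vaart and Wellner, 1996, Theorem 2.7.1).

- *Grothendieck's inequality.* For Hilbert space vectors of norm at most 1, $\sum\gamma_{ab}\langle u_a,v_b\rangle\le2\max\sum\gamma_{ab}\sigma_a\sigma'_b$, where the maximum is over signs.
- *Sudakov's inequality.* The $\eta$-entropy of a subset of a Hilbert space is at most $C(\mathcal W/\eta)^2$. Here $\mathcal W$ is its Gaussian width, the expected supremum of the isonormal process.
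- *Hölder entropy.* The unit $\alpha$-Hölder ball on $[0,1]$ has supremum-norm $\eta$-entropy at most $C\eta^{-1/\alpha}$. By rescaling, the bound is $Ch\eta^{-1/\alpha}$ for functions on an interval of length $h$ that vanish at an endpoint.

**Lemma 1.** *Let $J\subset[0,1]$ be an interval of length $h$, and let $0<\eta\le h^\alpha$. For every probability measure $Q$ on $[0,1]\times J$, the $\eta$-entropy of $\mathcal R_\alpha$ in $L_2(Q)$ is at most $C\eta^{-1/\alpha}(h^\alpha/\eta)^{1/(1+\alpha)}$.*

*Proof.* Write $R(s,t)=\langle y(s),y(t)\rangle$ in a Hilbert space, so that $\|y(s)-y(s')\|^2\le2|s-s'|^\alpha$. Cut $[0,1]$ into $2^j$ equal pieces and let $s_j$ be the left endpoint of the piece containing $s$. Define $t_k$ likewise from $2^k$ pieces of $J$. Choose $j_0\le j_1$ and $k_0\le k_1$ with

$$2^{j_0}\asymp\eta^{-1/(1+\alpha)},\quad 2^{j_1}\asymp\eta^{-1/\alpha},\quad 2^{k_0}\asymp(h^\alpha/\eta)^{1/(1+\alpha)},\quad 2^{k_1}\asymp h\eta^{-1/\alpha}.$$

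Up to an error $C\eta$, the value $R(s,t)$ equals

$$R(s,t_{k_0})+\{R(s_{j_0},t)-R(s_{j_0},t_{k_0})\}+\sum_{j_0<j\le j_1}\ \sum_{k_0<k\le k_1}\langle y(s_j)-y(s_{j-1}),\,y(t_k)-y(t_{k-1})\rangle .$$

The first term is determined by $2^{k_0}$ Hölder functions on $[0,1]$. The second is determined by the increments of $2^{j_0}$ Hölder functions on $J$. Their entropies are at most $C2^{k_0}\eta^{-1/\alpha}$ and $C2^{j_0}h\eta^{-1/\alpha}$.

The $(j,k)$ summand of the third term is constant on each rectangle of a $2^j\times2^k$ grid. The isonormal process assigns to these rectangles independent normal variables $\gamma_{ab}$ of total variance 1. Each of the $2^{2^j+2^k}$ sums $\sum\gamma_{ab}\sigma_a\sigma'_b$ is standard normal. By Grothendieck's inequality, the class of $(j,k)$ summands has width at most $C2^{-j\alpha/2}(h2^{-k})^{\alpha/2}(2^{j/2}+2^{k/2})$. Summing, the third term has width at most

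$$Ch^{\alpha/2}\big\{2^{j_1(1-\alpha)/2}\,2^{-k_0\alpha/2}+2^{-j_0\alpha/2}\,2^{k_1(1-\alpha)/2}\big\}.$$

Sudakov's inequality again gives entropy at most $C(2^{k_0}+2^{j_0}h)\eta^{-1/\alpha}$. Since $h\le1$, we have $2^{j_0}h\le C2^{k_0}$. Adding the three bounds and rescaling $\eta$ proves the lemma. ∎

**Lemma 2.** *Suppose each schedule specifies at most $C$ points, with expected number at most $Ch$. Let $\ell(D,f)$ be a bounded Lipschitz function of the values of $f$ at these points, uniformly in $D$, and zero when there are none. If $\mathcal F$ has $\eta$-entropy at most $\mathcal H$ in every $L_2(Q)$, then*

$$E\sup_{f\in\mathcal F}\Big|\frac1{nh}\sum_{i=1}^n\{\ell(D_i,f)-E\ell(D,f)\}\Big|\le C\eta+C\Big(\frac{1+\mathcal H}{nh}\Big)^{1/2}.$$

*Proof.* Symmetrize and condition on the schedules, which specify $\nu$ points in all. Passing to an $\eta$-net for their empirical law changes the sum by at most $C\eta\nu$. The expected maximum over the net is at most $C\{\nu(1+\mathcal H)\}^{1/2}$. Finally, $E\nu\le Cnh$. ∎

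### A.2 Upper bounds in Theorems 2 and 3

The formulas for $\rho$ follow from (4), because $\kappa_1\ge r$ exactly when $\alpha^2\ge r$, and $\kappa_1\ge\kappa_2$ exactly when $\alpha\ge1-2r$. All statements in this subsection are uniform over $\mathcal P$. Note that $\lambda^2\le nh$ and $\mathbb S1=O_p(1)$.

*Step 1: the pilot surface.* Given the schedules, each average defining $\widetilde R$ has bias $O\{(\log n)^{-\alpha}\}$ and variance $O\{(nh)^{-1/2}\}$. The count in a rectangle has variance at most $C$ times its mean. So all rectangles with mean count at least $2(nh)^{1/2}$ lie in $H$ with probability tending to one. The other rectangles have total $F_0$-mass $o(h)$. Chebyshev's inequality and a union bound give

$$\sup_H|\widetilde R-R|=o_p(1),\qquad F_0\{([0,1]\times J)\setminus H\}=o_p(h).\tag{7}$$

Use $|R|\ge R^2/L$ and (C.3) or (C.5). With probability tending to one,

$$\int_H|\widetilde R\,v^\top\varphi|\,d\omega\ge2ch\quad\text{for all unit vectors }v\in\mathbb R^d.\tag{8}$$

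We now condition on a first half of the sample for which (8) holds.

*Step 2: a reduction.* We show below that, with probability arbitrarily close to one, every unit $v$ admits scalar weights with

$$\mathbb S(w\,v^\top x)\ge c,\qquad\Phi(w)\le C.\tag{9}$$

The compact convex set $\{\mathbb S(wx):\Phi(w)\le C\}$ then has support function at least $c$ in every direction, so it contains the ball of radius $c$. Taking the $d$ coordinate directions shows that the program in Section 3.1 is feasible with optimal value $O_p(1)$.

*Step 3: proof of (9) when $\rho\le\kappa_1$.* Let $C_0$ bound $|\widetilde Rv^\top\varphi|$. For $f=v^\top x-g$ with $g\in c_0\lambda\mathcal G_\varphi$, put $\ell(D,f)=\sum_{e:z_e\in H}\min(|f_e|,C_0)$. For $|a|\le C_0$,

$$\min(|a-b|,C_0)+\min(|b|,C_0)\ge|a|.$$

Since $F_0,F_1\ge\omega$, (8) gives $E\ell(D,f)\ge2ch$.

By Lemma 1 and $\rho\le\kappa_1$, for large $n$ these functions $f$ have $\eta$-entropy at most

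$$C(c_0/\eta)^{1/\alpha+1/(1+\alpha)}\,nh+C\log(1/\eta).$$

Choose $\eta$ small and then $c_0$ small. By Lemma 2, with probability as close to one as desired, $\mathbb S|v^\top x-g|\ge c$ for all such $v$ and $g$. The minimax theorem turns this into

$$\max_{|w_e|\le1}\Big\{\mathbb S(w\,v^\top x)-c_0\lambda\sup_{g\in\mathcal G_\varphi}|\mathbb S(wg)|\Big\}\ge c.$$

Since $\mathbb S1=O_p(1)$ and $\lambda^2\le nh$, the maximizer satisfies (9).

*Step 4: proof of (9) when $\rho=\kappa_2>\kappa_1$.* Here $\alpha<1/(2p+1)$ and (C.5) applies. Fix $v$. By (8), for some $c_1>0$ the set $H_v=\{z\in H:|\widetilde Rv^\top\varphi|\ge c_1\}$ has $\omega$-mass at least $c_1h$.

Cut $[0,1]\times J$ into $N\asymp h\lambda^{2/\alpha}$ rectangles with sides at most $\lambda^{-1/\alpha}$. The measure $\omega$ has no atoms there. So $H_v$ contains $N$ disjoint sets, each inside one rectangle and of mass $\mu=c_1h/(2N)$. Note that $n\mu\to0$.

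Let $\nu$ count the sets that contain products of both labels. Using disjoint groups of subjects for the two labels gives $E\nu\ge cN(n\mu)^2\asymp\lambda^2$. Deleting one subject lowers $\nu$ by at most $C$, and these decreases sum to at most $2\nu$. The Efron–Stein inequality gives $\operatorname{Var}\nu\le CE\nu$. Thus $\nu\ge c\lambda^2$ with probability tending to one.

In each counted set, pick one product of each label. Give them opposite weights of size $nh/(2\nu)$, where the label-0 weight has the sign of $v^\top x_e$. Then

$$\mathbb S(w\,v^\top x)\ge c_1,\qquad \mathbb S|w|=2,\qquad \mathbb Sw^2/(nh)=1/\nu.$$

Each $g\in\mathcal G_\varphi$ varies by at most $C(\lambda^{-1}+\lambda^{-1/\alpha}/h)\le C/\lambda$ on a rectangle, so (9) holds. The same weights serve a fixed neighborhood of $v$, so finitely many $v$ suffice.

*Step 5: the error.* Let $b$ be the rescaled Taylor coefficients of $\beta$, so that $|b|\le C$ and $|\beta-\varphi^\top b|\le C/\lambda$ on $J$. In Model (1), $b=\beta$. The optimal weights depend only on the first half and on the schedules. Given these, $\mathbb S[w\{A+(1-A)\varphi^\top b\}Z]$ has mean

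$$\mathbb S(wR\,\varphi^\top b)+\mathbb S\{wAR(\beta-\varphi^\top b)\}.$$

Both terms, and the conditional standard deviation, are at most $C\Phi(w)/\lambda$. By (7) and the same variance bound, the matrix inverted in (5) is $I_d+o_p(1)$. Hence $\widetilde b-b=O_p(1/\lambda)$. ∎

### A.3 Proof of Theorem 1

Write $\boldsymbol\Lambda=\boldsymbol\Lambda(\beta)$ and $\bar{\boldsymbol\Lambda}=\boldsymbol\Lambda(\bar\beta)$. Let $\mathbf R$ be the vector $\mathbf g$ for $g=(R,R_2,R_3,R_4)$, so that $\mathbf m=\boldsymbol\Lambda\mathbf R$. By the definition of $\mathbf w$, we have $E(\mathbf w^\top\mathbf a)=\mathcal I$, and $E(\mathbf w^\top\boldsymbol\Lambda\mathbf g)=0$ for all bounded symmetric $g$. Also

$$\mathcal I\ge c\inf_{g_1}\int\{g_1^2+(R-\beta g_1)^2\}\,d\omega\ge\frac c{1+\beta^2}\int R^2\,d\omega>0.$$

*Part (a).* Fix a fold. Theorem 2(a) gives $\bar\beta-\beta=O_p(n^{-1/2})$, and $P(\bar\beta=0)\to1$ if $\beta=0$. In either case $\bar{\boldsymbol\Lambda}\mathbf g=\{1+o_p(1)\}\boldsymbol\Lambda\mathbf g$ entrywise, uniformly in $g$.

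The estimates $\widehat{\mathbf a}$ and $\widehat{\mathbf V}$ are bounded with probability tending to one, and they converge in probability to $\mathbf a$ and $\mathbf V_0$. When $\beta=0$, this uses (7) and $F_1\ll F_0$. Put $\widehat{\mathbf u}=\widehat{\mathbf a}-\bar{\boldsymbol\Lambda}\widehat{\mathbf g}$. Comparison with $g=0$ in (6) shows that $\|\widehat{\mathbf u}\|_n$ and $\|\boldsymbol\Lambda\widehat{\mathbf g}\|_n$ are at most $C$ with probability tending to one.

We first show that

$$\mathbb P_n\mathbf w^\top\boldsymbol\Lambda\widehat{\mathbf g}=o_p(1).\tag{10}$$

Let $[g]$ be $g$ truncated to $[-\Gamma,\Gamma]$. Then $|\boldsymbol\Lambda(\mathbf g-[\mathbf g])|\le\min(|\boldsymbol\Lambda\mathbf g|,\,C|\boldsymbol\Lambda\mathbf g|^2/\Gamma)$. So replacing $\widehat g$ by $[\widehat g]$ changes the left side of (10) by at most

$$C\{\mathbb P_n|\mathbf w|^21(|\mathbf w|>\Gamma^{1/2})\}^{1/2}+C\Gamma^{-1/2},$$

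which is small for large $\Gamma$.

For fixed $\Gamma$, we have $E(\mathbf w^\top\boldsymbol\Lambda[\mathbf g])=0$. By Lemma 1, the $\eta$-entropy of $\tau\mathcal G^4$ is at most $C(\tau/\eta)^{1/\kappa_1}=o(n)$. Approximate $\mathbf w$ in $L_1$ by a bounded function and apply Lemma 2. This gives $\sup_{g\in\tau\mathcal G^4}|\mathbb P_n\mathbf w^\top\boldsymbol\Lambda[\mathbf g]|=o_p(1)$, and (10) follows.

By (10), $\langle\widehat{\mathbf u},\mathbf V_0\mathbf w\rangle_n=\mathcal I+o_p(1)$. Also $\|\mathbf V_0\mathbf w\|_n^2=\mathcal I+o_p(1)$. A symmetric polynomial is a difference of polynomial covariances, so it lies in $\tau\mathcal G$ for large $n$. These polynomials are dense among the symmetric functions in $L_2$ of any finite measure on $[0,1]^2$. Comparison in (6) therefore gives $\|\widehat{\mathbf u}\|_n^2\le\mathcal I+o_p(1)$. Expanding $\|\widehat{\mathbf u}-\mathbf V_0\mathbf w\|_n^2$ yields

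$$\mathbb P_n|\widehat{\mathbf w}-\mathbf w|^2=o_p(1),\qquad \mathbb P_n\widehat{\mathbf w}^\top\widehat{\mathbf a}=\mathcal I+o_p(1).\tag{11}$$

The optimality condition for (6) is $\mathbb P_n\widehat{\mathbf w}^\top\bar{\boldsymbol\Lambda}(\mathbf g-\widehat{\mathbf g})\le0$ for all $g\in\tau\mathcal G^4$. Taking $\mathbf g=\pm\tau\mathbf R/L$ gives $\mathbb P_n\widehat{\mathbf w}^\top\bar{\boldsymbol\Lambda}\mathbf R=O_p(1/\tau)$.

The error of the fold's estimator, multiplied by $\mathbb P_n\widehat{\mathbf w}^\top\widehat{\mathbf a}$, equals

$$\mathbb P_n\widehat{\mathbf w}^\top(\mathbf Z-\mathbf m)+\mathbb P_n\widehat{\mathbf w}^\top\bar{\boldsymbol\Lambda}\mathbf R+(\beta-\bar\beta)\,\mathbb P_n\widehat{\mathbf w}^\top(\mathbf a-\widehat{\mathbf a}).$$

The last two terms are $o_p(n^{-1/2})$. Given the other fold and the schedules, $\mathbb P_n(\widehat{\mathbf w}-\mathbf w)^\top(\mathbf Z-\mathbf m)$ has mean zero and, by (11), variance $o_p(1/n)$. Averaging the folds proves the expansion and the normal limit.

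The same conditioning shows that $\widehat{\mathbf w}^\top(\mathbf Z-\widehat{\mathbf m})-\mathbf w^\top(\mathbf Z-\mathbf m)$ has empirical second moment $o_p(1)$. So the variance estimator is consistent.

*Part (b).* Put $\psi=\mathbf w^\top(\mathbf Z-\mathbf m)/\mathcal I$, so that $E\psi^2=1/\mathcal I$. We use Theorem 25.21 of van der Vaart (1998). It shows that $E\psi^2$ is a local asymptotic minimax lower bound under three conditions:

- the scores $\ell$ of a family of one-sided paths form a convex cone;
- $E(\psi\ell)$ is the derivative of $\beta$ along each path;
- $\psi$ lies in the closed linear span of the scores.

Let $\boldsymbol\zeta$ be $(\mathbf Z-\mathbf m)1(|\mathbf Z|\le\Gamma)$, centered given $D$. As $\Gamma\to\infty$, the matrix $\mathbf V_\Gamma=E(\mathbf Z\boldsymbol\zeta^\top\mid D)$ tends to $\mathbf V$ uniformly. For bounded $\mathbf u(D)$ and large $\Gamma$, the function $\ell_{\mathbf u}=\boldsymbol\zeta^\top\mathbf V_\Gamma^{-1}\mathbf u$ is bounded, with $E(\ell_{\mathbf u}\mid D)=0$ and $E(\mathbf Z\ell_{\mathbf u}\mid D)=\mathbf u$.

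Consider the convex cone of bounded $\ell$ such that $E(\ell\mid D)=0$ and $E(\mathbf Z\ell\mid D)=b\mathbf a+\boldsymbol\Lambda\mathbf g$, where $b\in\mathbb R$ and the $g_k$ are polynomial covariances. Take $\mathbf u=b(A_eg_1(z_e))_e$. For small $t\ge0$, the law with relative density $1+t\ell+t^2\ell_{\mathbf u}$ has conditional mean $\boldsymbol\Lambda(\beta+tb)(\mathbf R+t\mathbf g)$. It lies in the model, its score is $\ell$, and $E(\psi\ell)=b$.

As $\Gamma\to\infty$, $\ell_{\mathbf u}\to\mathbf u^\top\mathbf V^{-1}(\mathbf Z-\mathbf m)$ in $L_2$ for every bounded $\mathbf u$. By density of the symmetric polynomials, $\psi$ is in the closed span of the cone.

*Part (c).* Move the slope to $\beta+tb$. Add $tG$ and $tG'$ to the covariances of $X$ and $\epsilon$, where $G,G'$ are polynomial covariances and $t\ge0$. The derivative of $\mathbf m$ is $\dot{\mathbf m}=b\mathbf a+\boldsymbol\Lambda\mathbf g$, with

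$$g_1=g_3=G,\qquad g_2=g_4=2b\beta R+\beta^2G+G'.$$

The conditional Gaussian laws are uniformly nondegenerate because $\mathbf V=\mathbf V_0$. Their score is linear in the extended vector, so it equals $\dot{\mathbf m}^\top\mathbf V^{-1}(\mathbf Z-\mathbf m)$. These scores form a convex cone and have inner product $b$ with $\psi$.

Kinds 1 and 2 are located off the diagonal, and kinds 3 and 4 on it. One symmetric polynomial can therefore approximate arbitrary $g_1$ and $g_3$ simultaneously in $L_2$, and likewise $g_2$ and $g_4$. So $\psi$ is again in the closed span. ∎

### A.4 Lower bounds in Theorems 2 and 3

The proof hides the regions where both labels occur among regions where the labels occupy separate points. In the latter, $R$ can absorb a change in the slope. The next lemma makes the two types of region indistinguishable.

**Lemma 3.** *Let $P_0^\ell$ be the law of $\ell$ iid uniform draws from a finite set. Let $P_k^\ell$ be the law of $\ell$ draws with replacement from $k$ iid uniform elements of that set. For each $K\ge1$ there are numbers $c_k$, $4K^2\le k\le16K^4$, with $\sum|c_k|\le2$ and $P_0^\ell=\sum_kc_kP_k^\ell$ for all $\ell\le K$.*

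*Proof.* Group the draws by which of the $k$ elements they select. A given partition into $j$ groups has probability $y^{\ell-j}\prod_{i<j}(1-iy)$, where $y=1/k$. So $P_k^\ell$ is a polynomial in $y$ of degree at most $K$, and its value at $y=0$ is $P_0^\ell$.

Let $y_0=1/(4K^2)$. Every point of $[0,y_0]$ is within $y_0^2$ of a node $1/k$. For a polynomial $q$ of degree at most $K$, Markov's polynomial inequality gives $\sup|q'|\le2K^2y_0^{-1}\sup|q|$ on $[0,y_0]$. Hence $|q(0)|\le\sup|q|\le2\max_k|q(1/k)|$. The Hahn–Banach theorem supplies the $c_k$. ∎

Fix disjoint closed intervals $\mathcal T_0,\mathcal T_1,\mathcal T_2\subset[0,1]$, with $t_0$ interior to $\mathcal T_2$. Fix a smooth $\chi$ with values in $[0,1]$, equal to 1 on $[-1,1]$ and to 0 outside $[-2,2]$. In Model (2), keep $J$ and $h$ from Section 3.1. In Model (1), now take $J=\mathcal T_2$ and $h=|J|$.

Suppose first that $\alpha<\sqrt r$, so that $\rho=\max(\kappa_1,\kappa_2)$. Put

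$$\delta=n^{-\rho},\quad N=\lceil\delta^{-1/\alpha}\rceil,\quad B=\lceil nh/N\rceil,\quad M=\lceil hN/B\rceil,$$

$$K=\lceil\log n\rceil,\quad k_*=16K^4,\quad\theta=\delta k_*^{-3/2}.$$

By (4), each of $B$, $M$ and $N/M$ grows as a positive power of $n$, and

$$B^{1+\alpha}h^{-\alpha}\delta\asymp(n\delta^{1/\kappa_1})^{1+\alpha}\le1,\qquad nh\delta^2/M\asymp(n\delta^{1/\kappa_2})^2\le1.\tag{12}$$

The two hypotheses are indexed by $u=\pm1$. Take $\beta_u=1+u\theta$ in Model (1), and $\beta_u(t)=1+u\theta\chi\{4(t-t_0)/h\}$ in Model (2). The latter has the smoothness required in (C.5) because $\theta\le h^p$.

*Step 1: a random schedule law.* Take $N$ equally spaced points $s_1,\dots,s_N$ in the middle third of $\mathcal T_1$, called *rows*. Cut $J$ into $B$ equal *segments*, and each segment into $M$ equal *cells* of length $\Delta\asymp1/N$. A *block* is a pair of a row and a segment. Its $2M$ *sites* are the pairs of a cell and a label.

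Assign states to the blocks independently. With probability $1/(1+\sum|c_k|)\ge1/3$, a block is *flat*. With probability $|c_k|/(1+\sum|c_k|)$, it receives $k$ iid uniform sites, called *atoms*. Such a block is *active* if $c_k>0$. This prior is the same under both hypotheses.

Given the states and atoms, a subject draws a uniform row $s$, a uniform $t\in\mathcal T_2$ and a fair label $A$. If $(s,t)$ lies in a block that is not flat, redraw $(t,A)$ by choosing one of its atoms uniformly and taking $t$ uniform in that atom's cell.

Fix distinct $t',t''\in\mathcal T_0$. If $A=0$, the covariate is measured at $(s,t)$ and the response at $(t',t'')$. If $A=1$, the covariate is measured at $(s,t')$ and the response at $(t,t'')$.

*Step 2: a good event.* In an active block, consider the cell centers of its atoms, counted with multiplicity, and the endpoints of its segment. Let $\sigma$ be the smallest distance between two of these points. Call the block *usable* if $\sigma\ge16\Delta$. For $y\ge\Delta$,

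$$P(\text{active},\ \sigma\le y)\le Ck_*^2\,yB/h.\tag{13}$$

Since $\alpha<1$, this gives $E(\sigma^{-\alpha};\text{usable})\le Ck_*^2(B/h)^\alpha$. By (12), the sum of $\sigma^{-\alpha}$ over the usable blocks of a row has mean at most $Ck_*^2/\delta$. Its terms are independent and at most $C/\delta$. Chernoff bounds and a union bound show that, with probability tending to one:

1. in every row, this sum is at most $Ck_*^2/\delta$;
2. every segment has at least $N/4$ flat blocks;
3. for every cell, the probabilities given to it by the $N$ blocks of its segment sum to at most $2N/M$.

Call this the good event.

*Step 3: the covariate process.* Work on the good event, and put $\chi_{jl}(t)=\chi(2^jt-l)$. Consider a label-1 atom with cell center $y$ in a usable block. Choose $j$ with $\sigma/16<2^{-j}\le\sigma/8$, and let $l$ be an integer nearest to $2^jy$. Then $\chi_{jl}=1$ on the atom's cell, and its support lies within $5\sigma/16$ of $y$. Within a row, these supports are disjoint, stay inside their segments, and miss the cells of all other atoms.

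Attach to this atom the coefficient $\gamma=\beta_{-u}(y)/\beta_u(y)-1=O(\theta)$. With iid standard normal $\xi_{jl}$, define

$$f_i=\sum\gamma\chi_{jl},\qquad G_i=\sum\gamma\,2^{j\alpha/2}\xi_{jl},\qquad G(t)=\sum_{\Delta<2^{-j}\le1}\ \sum_l2^{-j\alpha/2}\chi_{jl}(t)\xi_{jl}.$$

The first two sums run over the label-1 atoms in usable blocks of row $i$. Then $\operatorname{Cov}\{G_i,G(t)\}=f_i(t)$, and

$$|f_i|\le C\delta,\qquad |f_i'|\le C\delta N,\qquad \operatorname{Var}G_i\le C\theta^2k_*^3/\delta=C\delta.$$

The covariance of $G$ is bounded. It is also $\alpha$-Hölder, since $\sum_j2^{-j\alpha}\min(1,2^jy)\le Cy^\alpha$.

Let $\phi_1,\phi_2$ be fixed smooth functions with disjoint supports that vanish on $\mathcal T_0$ and equal 1 on $\mathcal T_1$ and $\mathcal T_2$, respectively. Let $\chi_i^*(t)=\chi\{CN(t-s_i)\}$ have disjoint supports in $\mathcal T_1$. With further independent standard normals $\zeta_0,\zeta_1,\zeta_2$, put

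$$X^0=(\phi_1+\phi_2)\zeta_0+\phi_2G+\sum_i\chi_i^*G_i,\qquad X=X^0+(C_1-\operatorname{Var}X^0)^{1/2}(\phi_1\zeta_1+\phi_2\zeta_2).$$

Here $C_1$ is a fixed constant with $C_1\ge1+\sup_t\operatorname{Var}X^0(t)$.

The terms of the covariance of $X^0$ that involve the $G_i$ are bounded by $C\delta$ and have Lipschitz constant $C\delta N$. Since $\delta\asymp N^{-\alpha}$, they are $\alpha$-Hölder with a bounded constant. The square root is bounded away from zero, so it is also $\alpha$-Hölder. Thus $X$ is a smooth Gaussian process of finite rank with $R\in C\mathcal R_\alpha$. Moreover,

$$R(s_i,t)=1+f_i(t)\quad(t\in\mathcal T_2),\qquad R(t,t)=C_1\quad(t\in\mathcal T_1\cup\mathcal T_2).$$

Take the $U_{ij}$ standard normal. Let $\epsilon(t)$ be independent Gaussian noise with variance $1+\{2-\beta_u(t)^2\}R(t,t)$. On flat blocks and outside $J$, both labels are equally likely and $R(s_i,t)=1$. Items 2 and 3 of the good event then give (C.3) or (C.5). So the law belongs to $\mathcal P$ when $L$ is large.

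*Step 4: comparison of the hypotheses.* Measurements in $\mathcal T_0$ are independent standard normal. A subject's other two measurements are bivariate normal and uniformly nondegenerate. Their variances depend only on $A$, and their covariance is $\beta_u(t)^A\{1+f_i(t)\}$.

Define an ideal experiment by replacing this covariance with $\beta_{-u}(t)^A$ in active blocks and $\beta_u(t)^A$ elsewhere. The two covariances agree outside active blocks. They differ by $O(\theta/M)$ in usable blocks and by $O(\theta)$ in the other active blocks. By (12) and (13), the Kullback–Leibler divergence between the real and ideal samples, averaged over the good event, is at most

$$Cnh\theta^2(M^{-2}+k_*^2/M)\le C/k_*\to0.$$

Now consider the ideal experiment under the unconditioned prior. The assignment of subjects to blocks is independent of the states and atoms. Each block count is binomial with mean at most $C$. So all counts are at most $K$, except with probability at most $NB\,C^K/K!\to0$.

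Given such an assignment, the blocks are independent. For a block with $\ell\le K$ subjects, Lemma 3 gives

$$P_0^\ell+\sum_{c_k<0}|c_k|P_k^\ell=\sum_{c_k>0}c_kP_k^\ell.$$

Hence, given all schedules, the blocks are active independently with probability exactly $1/2$. Changing $u$ to $-u$ has the same effect as exchanging active and inactive blocks. The two ideal mixtures therefore agree on the event that all counts are at most $K$.

By Pinsker's inequality, the two real mixtures, with the prior conditioned on the good event, are at total variation distance $o(1)$. Their targets differ by $2\theta\asymp n^{-\rho}(\log n)^{-6}$. So every estimator errs by at least $\theta$ with probability at least $1/2-o(1)$ under some law in $\mathcal P$.

*Step 5: the case $\alpha\ge\sqrt r$.* Use the schedule of Step 1 with one row and no redrawing. In Step 3 take $G=G_i=f_i=0$, and set $\theta=cn^{-r}$. The two laws lie in $\mathcal P$. Their samples have Kullback–Leibler divergence at most $Cnh\theta^2\le Cc^2$. For small $c$ their total variation distance is at most $1/2$, which gives the bound $n^{-r}$. ∎
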